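\documentclass[12pt]{amsart}
\usepackage{amssymb}

\subjclass[2020]{22D25, 53D22, 57S05}
\keywords{Hamiltonian diffeomorphism, character, finite factor representation, configuration space}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Characters of Hamiltonian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the characters of the abstract group of Hamiltonian diffeomorphisms of a closed symplectic manifold. They are classified, up to their values on diffeomorphisms whose fixed set has a boundary of positive volume, by characters of extended framed braid groups. The characters that are continuous in the Hamming metric are exactly the mixtures of powers of the volume of the fixed set.
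\end{abstract}

\maketitle

\section{Introduction}

A \emph{character} of a group $G$ is a positive definite class function $\chi$ with $\chi(1)=1$. The extreme characters are the traces of finite factor representations. Thoma \cite{Th} found them for the infinite symmetric group, and Vershik and Kerov \cite{VK} related his answer to actions on probability spaces. If $G$ preserves a probability measure $\mu$, then
\begin{equation}\label{eq:fix}
\chi(g)=\mu(\Fix g)^k,\qquad k=0,1,2,\ldots,
\end{equation}
is a character (we put $0^0=1$). Vershik \cite{V} raised the problem of recovering the characters of other large groups from fixed point sets. He considered countable groups, but the question makes sense for any group.

In this paper we study it for the group $G=\Ham(M)$ of Hamiltonian diffeomorphisms of a closed connected symplectic manifold $(M,\omega)$ of dimension $2n\geq 2$. We denote by $\mu$ the Liouville measure of total mass one. Characters are not assumed to be continuous or measurable.

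Besides \eqref{eq:fix}, there is the regular character $\delta$, which vanishes at all $g\neq 1$. There are also characters that take into account the action and the braiding of fixed points. Let $X_k$ be the space of $k$-element subsets of $M$, with the probability measure $\mu_k$ induced by $\mu^k$. For $x\in X_k$, let $K_x$ be the group of those $g\in G$ that are the identity near $x$, and let $N_x$ be the commutator subgroup of the compactly supported Hamiltonian group of $M\setminus x$. The quotients $K_x/N_x$ form a $G$-equivariant bundle of groups on $X_k$. Its fiber $\Pi_k$ is part of an exact sequence
$$
\R^k\to \Pi_k\to \pi_1(\Fr_k)/\pi_1(G)\to 1
$$
where $\Fr_k$ is the space of $k$-tuples of symplectic frames at distinct points (cf. \ref{ss:Pi}). An equivariant family $\psi=(\psi_x)$ of characters of the fibers defines a character of $G$, namely
\begin{equation}\label{eq:induced}
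\chi_\psi(g)=\int_{x\subset \Fix^\circ g}\psi_x(g)\,d\mu_k(x).
\end{equation}
Here $\Fix^\circ g$ is the interior of $\Fix g$.

Call $g$ \emph{tame} if the boundary of $\Fix g$ has measure zero. Our main result, Theorem \ref{thm:main}, says that every character of $G$ is given on all tame elements by a unique convex combination
\begin{equation}\label{eq:intro}
\chi=w_\infty\delta+\sum_{k\geq 0}w_k\chi_{\psi_k}.
\end{equation}
For an arbitrary $g$, it bounds the difference of the two sides in terms of the measures of $\Fix g$ and $\Fix^\circ g$. It follows that an extreme character other than $1$ and $\delta$ satisfies $|\chi(g)|\leq\mu(\Fix g)^k$ for some $k\geq 1$ and all $g$. Another consequence is that $G$ has no nontrivial homomorphism to the unitary group of a finite von Neumann algebra with separable predual.

If $\chi$ is continuous in the \emph{Hamming metric} $d(g,h)=\mu\{y:gy\neq hy\}$, the answer is simpler and holds on the whole group. Such a character is a countable convex combination of the characters \eqref{eq:fix} (Theorem \ref{thm:Hamming}). Without continuity this is false. On the two-sphere, for example, $\Pi_1=\R$, and \eqref{eq:induced} includes the integrals
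$$
\int_{\Fix^\circ g}e^{i\lambda\Cal_x(g)}\,d\mu(x)
$$
where $\Cal_x$ is the Calabi invariant of $S^2\setminus x$.

\begin{remark}\label{rmk:limits}
We do not classify the values of discontinuous characters on elements that are not tame. These values are not determined by the data in \eqref{eq:intro}. For instance, $\mu(\Fix g)$ and $\mu(\Fix^\circ g)$ are different characters that agree on tame elements (Remark \ref{rmk:fat}).
\end{remark}

Let us outline the proof. For an open set $U$, let $P(U)$ be the projection onto the vectors fixed by the commutator subgroup of $\Ham_c(U)$ in the representation defined by $\chi$. A small cube has many disjoint translates, and this gives a bound on traces of these projections in terms of volume (in \ref{ss:estimate}). The bound shows that removing a compact null set from $U$ does not change $P(U)$. Hence all the $P(U)$ commute, and they define a random closed subset of $M$. This subset is either finite or all of $M$. The first case leads to \eqref{eq:induced} and the second to $\delta$.

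\begin{remark}\label{rmk:history}
The closest earlier results are due to Dudko \cite{D} and to Dudko and Medynets. They concern full groups and inductive limits of symmetric groups \cite{D}, \cite{DM1}, Higman--Thompson groups \cite{DM2}, and, recently, full groups of Cantor minimal systems \cite{DM3}. Projections onto the invariant vectors of local subgroups are a basic tool of this line of work, and we take them from it. Theorem \ref{thm:Hamming} is the analog for $\Ham(M)$ of the description of continuous characters of full groups in \cite{D} and \cite{DM1}. The groups in these papers either contain large finite symmetric groups that permute pieces of the space, or can compress an open set into a smaller one. Neither device is available for $\Ham(M)$, and we know of no earlier description of its characters. For related results on invariant random subgroups, cf. \cite{Z}. Configuration spaces and braid groups entered the representation theory of diffeomorphism groups in \cite{VGG} and \cite{GMS}.
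\end{remark}

\section{Local subgroups and their invariant vectors}

\subsection{The groups $G(U)$}\label{ss:local}
For an open set $U\subset M$, let $\Ham_c(U)$ be the group of time-one maps of time-dependent Hamiltonians with compact support in $U$. Put
$$G(U)=[\Ham_c(U),\Ham_c(U)].$$
If $U\neq M$ is connected and nonempty, then $\int_0^1\!\int H_t\,d\mu\,dt$ defines the Calabi homomorphism $\Cal:\Ham_c(U)\to\R/\Lambda_U$, where $\Lambda_U$ is the group of values of this integral on loops. We use the following results of Banyaga (\cite{B1}; \cite{B2}, Chapter 4).
\begin{itemize}
\item For any open cover of $U$, the group $\Ham_c(U)$ is generated by the groups $\Ham_c(B)$, where $B$ runs through the Darboux balls subordinate to the cover.
\item The group $G=G(M)$ is simple. If $U\neq M$ is connected and nonempty, then $G(U)$ is the kernel of $\Cal$, and it is simple.
\end{itemize}

\begin{lemma}\label{lemma:fragment}
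If $U=\bigcup U_i$, then the groups $G(U_i)$ generate $G(U)$.
\end{lemma}
\begin{proof}
We may assume that $U$ is connected. Let $\Gamma$ be generated by the groups $G(B)$ for all subordinate balls $B$. By simplicity, it is enough to show that $\Ham_c(U)$ normalizes $\Gamma$. Let $f\in\Ham_c(B_0)$ and $h\in G(B)$, where both balls are subordinate. If $B_0\subset B$, then $fhf^{-1}\in G(B)$. Otherwise there is $f_0\in\Ham_c(B_0\setminus\supp h)$ such that $ff_0$ has zero Calabi invariant in $B_0$. Then $fhf^{-1}=(ff_0)h(ff_0)^{-1}\in\Gamma$.
\end{proof}

We also need two standard ways of moving things around (cf. \cite{MS}). First, let $C$ be a compact set in a Darboux chart, and suppose that $C+[0,1]v$ lies in an open subset $W$ of the chart. Then some element of $G(W)$ is the translation by $v$ near $C$. One cuts off a linear Hamiltonian and corrects its integral away from $C+[0,1]v$. We call this element a \emph{cut-off translation}. Second, let $U$ be connected. Then any germs of symplectomorphisms, taking finitely many distinct points of $U$ to distinct points of $U$, are the germs of one element of $G(U)$.

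\subsection{The projections $P(U)$}\label{ss:P}
Fix a character $\chi$ of $G$. Let $\pi$ be its GNS representation, and put $\cM=\pi(G)''$. The algebra $\cM$ has a faithful normal tracial state $\tau$ with $\tau(\pi(g))=\chi(g)$. The facts on von Neumann algebras that we use are in \cite{T}, Chapter V.

Let $P(U)\in\pi(G(U))''$ be the orthogonal projection onto the $G(U)$-invariant vectors. One has
\begin{equation}\label{eq:P}
\pi(g)P(U)\pi(g)^{-1}=P(gU);\qquad P\Big(\bigcup U_i\Big)=\bigwedge P(U_i).
\end{equation}
The second equality follows from Lemma \ref{lemma:fragment}. If $U$ and $V$ are disjoint, then $P(U)$ and $P(V)$ commute. In this case put
$$\nu_V(U)=\tau\big((1-P(U))P(V)\big).$$
The trace is subadditive on joins of projections, so $\nu_V$ is subadditive on open subsets of $M\setminus V$.

\subsection{An estimate by volume}\label{ss:estimate}
Cubes in a Darboux chart are open and have edges parallel to the axes. A \emph{box} is a cube $V=(0,r)^{2n}$ in a Darboux chart that contains $[0,2r]\times[0,r]^{2n-1}$. Boxes form a base of the topology, and $M\setminus\overline V$ is connected for any box $V$.

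\begin{lemma}\label{lemma:estimate}
For any box $V$ there are a constant $C$ and a cover of $M\setminus\overline V$ by Darboux charts $W\subset M\setminus\overline V$ such that
$$\nu_V(Q)\leq C\mu(Q)$$
for all sufficiently small cubes $Q$ with $\overline Q\subset W$.
\end{lemma}
\begin{proof}
Put $V^+=(r,2r)\times(0,r)^{2n-1}$. Any point of $M\setminus\overline V$ is moved into $V^+$ by an element of $G(M\setminus\overline V)$, and such elements preserve $\nu_V$. So it is enough to treat $W=V^+$.

Let $Q$ have side $\varepsilon\leq r/4$. Place $b\geq (r/4\varepsilon)^{2n}$ translates $Q_1,\ldots,Q_b$ of $Q$ on a lattice of mesh $2\varepsilon$, with their closures in $V$. Number them so that the first coordinates of their centers do not decrease. Slide $Q$ within $V^+$ until it differs from $Q_j$ only in the first coordinate, and then slide it along the first axis onto $Q_j$. This motion avoids $\overline Q_i$ for $i<j$. Therefore two cut-off translations give an element $f_j\in G$ such that $f_jQ=Q_j$ and $f_j$ is the identity on $Q_i$ for $i<j$. In particular $Q_i\subset f_jV$ for $i<j$, and
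$$
\pi(f_j)(1-P(Q))P(V)\pi(f_j)^{-1}\leq (1-P(Q_j))\prod_{i<j}P(Q_i).
$$
The projections on the right are mutually orthogonal. Hence $b\,\nu_V(Q)\leq 1$.
\end{proof}

\begin{lemma}\label{lemma:null}
If $Y$ is compact and $\mu(Y)=0$, then $P(U\setminus Y)=P(U)$ for all open $U$.
\end{lemma}
\begin{proof}
We may assume that $U$ and $Y$ are nonempty. If $V$ is a box with $\overline V\cap Y=\emptyset$, then $Y$ can be covered by finitely many cubes as in Lemma \ref{lemma:estimate}, of arbitrarily small total measure. Thus
\begin{equation}\label{eq:inf}
\inf\nu_V(W)=0,
\end{equation}
where $W$ runs through the neighborhoods of $Y$ that are disjoint from $V$.

Let $z$ be the join of the projections $P(W)$ for all nonempty $W$. For $y\in M$, let $P_y$ be the join of those with $y\in W$. Applying \eqref{eq:inf} to the set $\{y\}$, we get $P(V)\leq P_y$ for any box with $y\notin\overline V$. Every nonempty open set contains such a box. Hence $P_y=z$.

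Take $y\notin Y$ and $\eta>0$. Since $\tau$ is normal, a small box $V$ around $y$ satisfies $\overline V\cap Y=\emptyset$ and $\tau(z-P(V))<\eta$. By \eqref{eq:inf}, some neighborhood $W$ of $Y$ satisfies
$$\tau(z-P(W))\leq \tau(z-P(V))+\nu_V(W)<2\eta.$$
By \eqref{eq:P},
$$P(U\setminus Y)\wedge P(W)\leq P(U)\leq P(U\setminus Y)\leq z.$$
The trace of the first projection is at least $\tau(P(U\setminus Y))-2\eta$. Since $\eta$ is arbitrary and $\tau$ is faithful, the lemma follows.
\end{proof}

\begin{cor}\label{cor:commute}
All the projections $P(U)$ commute.
\end{cor}
\begin{proof}
Suppose first that $Y=\partial U_1\cup\partial U_2$ is null. The open sets $U_1\cap U_2$, $U_1\setminus\overline U_2$, $U_2\setminus\overline U_1$ are disjoint, so their projections commute. By Lemma \ref{lemma:null}, each $P(U_i)$ is a product of two of them. An arbitrary open set is a union of balls with null boundaries, and it remains to use \eqref{eq:P}.
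\end{proof}

\section{The spectral measure of a character}

\subsection{The random closed set}\label{ss:random}
Equip the set of closed subsets $Z\subset M$ with the $\sigma$-algebra generated by the sets $\{Z:Z\cap U=\emptyset\}$ for open $U$. On each $X_k$ it induces the Borel $\sigma$-algebra. Note that $X_0=\{\emptyset\}$.

\begin{prop}\label{prop:E}
There is a unique measure $E$ on this $\sigma$-algebra, with values in the projections of $\cM$, such that
\begin{equation}\label{eq:E}
E\{Z:Z\cap U=\emptyset\}=P(U)
\end{equation}
for all open $U$. It satisfies $\pi(g)E(A)\pi(g)^{-1}=E(gA)$, and it is carried by $\{M\}\cup\bigcup_{k\geq0}X_k$. The restriction of $\tau\circ E$ to $X_k$ is $w_k\mu_k$ for a constant $w_k\geq 0$.
\end{prop}
\begin{proof}
Let $(B_i)$ be a countable base of the topology. The commuting projections $P(B_i)$ have a joint spectral measure on the set of sequences $(e_i)$ of zeros and ones. Let $E$ be its image under
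$$(e_i)\mapsto Z=M\setminus\bigcup_{e_i=1}B_i.$$
If $B_j$ is covered by $B_{i_1},\ldots,B_{i_m}$, then $e_j\geq e_{i_1}\cdots e_{i_m}$ almost everywhere, by \eqref{eq:P}. There are countably many such relations. When they all hold, compactness shows that $Z\cap U=\emptyset$ if and only if $e_j=1$ for all $j$ with $\overline B_j\subset U$. This gives \eqref{eq:E}. The sets in \eqref{eq:E} are closed under finite intersections. So $E$ is unique, and its equivariance follows from \eqref{eq:P}.

Let $V$ be a box, and let $K$ be a compact subset of one of the charts of Lemma \ref{lemma:estimate}. Cover $K$ by $O(\varepsilon^{-2n})$ cubes of side $\varepsilon$, and let $m_\varepsilon(Z)$ be the number of them that meet $Z$. By Lemma \ref{lemma:estimate}, the integral of $m_\varepsilon$ over $\{Z\cap V=\emptyset\}$ with respect to $\tau\circ E$ stays bounded as $\varepsilon\to0$. If $Z\cap K$ is infinite, then $m_\varepsilon(Z)\to\infty$. By Fatou's lemma, $Z\cap K$ is finite for almost all $Z$ that avoid $V$. Now let $V$ run through a countable base of boxes, and let $K$ run through countably many sets whose interiors cover $M\setminus\overline V$. Any $Z\neq M$ is a compact subset of some $M\setminus\overline V$. Therefore almost every $Z\neq M$ is finite.

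Near any point, $X_k$ is a product of $k$ disjoint cubes, and all small translations of $\R^{2nk}$ are locally realized by cut-off translations. A finite $G$-invariant measure on $X_k$ is therefore locally a constant multiple of $\mu_k$. The constant is the same everywhere because $G$ is transitive on $X_k$.
\end{proof}

The projections $z_k=E(X_k)$ and $z_\infty=E\{M\}$ are central in $\cM$, and their sum is $1$. Put $w_\infty=\tau(z_\infty)$.

\subsection{The regular part}\label{ss:regular}

\begin{lemma}\label{lemma:regular}
If $g\neq1$, then $\tau(\pi(g)z_\infty)=0$.
\end{lemma}
\begin{proof}
Assume that $z_\infty\neq 0$. Choose a ball $B$ with $gB\cap B=\emptyset$, and put $\cN=\pi(G(B))''z_\infty$.

Every finite dimensional representation of $G(B)$ is trivial. Indeed, a nontrivial one would be faithful. Choose disjoint balls $B_1,B_2,\ldots$ in $B$. The groups $G(B_i)$ are nonabelian and commute with each other. So the commutants of the groups $G(B_1)\cdots G(B_m)$ would form an infinite strictly decreasing chain of spaces of matrices.

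Suppose that $\cN$ has a summand of type ${\rm I}_d$, with unit $e\neq0$. It is an algebra of continuous $d\times d$ matrix functions on a compact space. Evaluating at points, we see that $\pi(h)e=e$ for all $h\in G(B)$. Thus $e\leq P(B)z_\infty=0$, a contradiction. So $\cN$ is of type ${\rm II}_1$.

For any $m$ we can therefore write $z_\infty=p_1+\ldots+p_m$, where the $p_j$ are equivalent projections in $\cN$. The projections $q_j=\pi(g)p_j\pi(g)^{-1}$ lie in $\pi(G(gB))''z_\infty$, so they commute with $\cN$. Hence $\tau(p_iq_j)$ does not depend on $i$, and it equals $\tau(q_j)/m$. Finally,
$$
|\tau(\pi(g)z_\infty)|=\Big|\sum_j\tau(p_j\pi(g)p_j)\Big|=\Big|\sum_j\tau(p_jq_j\pi(g))\Big|\leq\sum_j\tau(p_jq_j)\leq\frac1m .
$$
Let $m\to\infty$.
\end{proof}

\section{Characters attached to configurations}

\subsection{The groups $\Pi_k$}\label{ss:Pi}
Let $x=\{x_1,\ldots,x_k\}\in X_k$. Recall that $K_x$ consists of the elements of $G$ that are the identity near $x$, and that $N_x=G(M\setminus x)$. Both groups are normal in the stabilizer of $x$. Put $\Pi_k=K_x/N_x$. The group $\Pi_0$ is trivial. The following description of $\Pi_k$ is not needed for the proofs of the main theorems. Homotopy groups of $G$ and of its subgroups are defined by smooth families.

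\begin{prop}\label{prop:Pi}
There is an exact sequence
$$\R^k\to\Pi_k\to\pi_1(\Fr_k)/\pi_1(G)\to1,$$
where $\pi_1(G)$ is mapped to $\pi_1(\Fr_k)$ by evaluation on a tuple of frames at $x$.
\end{prop}
\begin{proof}
The evaluation map $G\to\Fr_k$ is onto and has local sections, given by cut-off Hamiltonians of degree at most two. Its fiber $G^1$ consists of the elements whose $1$-jets at all $x_i$ are those of the identity. Thus $\pi_0(G^1)=\pi_1(\Fr_k)/\pi_1(G)$.

Let $f_s$ be a compact smooth family in $G^1$. Near $x_i$ it has generating functions $S_s$ that vanish to third order, the identity corresponding to $S=0$. Cut them off in a ball of radius $\varepsilon$. The result is $O(\varepsilon)$ in the $C^2$ norm, so it generates a family $\bar f_s$ that is supported in small balls and equals $f_s$ near $x$. Scaling the generating functions contracts $\bar f_s$ to the identity within $G^1$. The family $\bar f_s^{-1}f_s$ lies in $K_x$. If $f_s$ is a path with ends in $K_x$ and $\varepsilon$ is small, the ends do not change. Hence $\pi_0(G^1)=K_x/K_x^0$, where $K_x^0$ consists of the time-one maps of Hamiltonians $H_t$ that are locally constant on a neighborhood of $x$. Clearly $N_x\subset K_x^0$.

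Choose functions $F_i$ with disjoint supports and zero mean, such that $F_i=1$ near $x_i$. Send $a\in\R^k$ to the time-one map $\phi_a$ of $\sum a_iF_i$. Let $g\in K_x^0$ be generated by $H_t$ as above, normalized to have zero mean. Compose its isotopy with that of $-\sum H_t(x_i)F_i$. The resulting Hamiltonian has zero mean and vanishes near $x$. So $g\in N_x\phi_a$, where $a_i=\int_0^1H_t(x_i)\,dt$.
\end{proof}

\subsection{The characters $\chi_\psi$}\label{ss:induced}

\begin{definition}
An \emph{invariant character} of $\Pi_k$ is a family of characters $\psi_x$ of the groups $K_x/N_x$, $x\in X_k$, such that
$$\psi_{fx}(fgf^{-1})=\psi_x(g)\qquad (f\in G,\ g\in K_x).$$
\end{definition}

Since $G$ is transitive on $X_k$, this is the same as a character of one fiber that is invariant under the stabilizer.

\begin{lemma}\label{lemma:induced}
Let $\psi$ be an invariant character of $\Pi_k$. For any $g$, the function $x\mapsto\psi_x(g)$ is locally constant on the open set $\{x\subset\Fix^\circ g\}$. Formula \eqref{eq:induced} defines a character of $G$.
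\end{lemma}
\begin{proof}
Any configuration close to $x$ has the form $fx$, where $f$ is supported in $\Fix^\circ g$. Such an $f$ commutes with $g$, which proves the first claim. For each $x$, the extension of $\psi_x$ by zero from $K_x$ to $G$ is positive definite. So is the integral $\chi_\psi$ of these extensions. It is a class function because $\mu_k$ is invariant.
\end{proof}

\subsection{Perturbation of fixed sets}\label{ss:perturb}

\begin{lemma}\label{lemma:perturb}
Let $g\in G$, and let $D\neq M$ be a closed subset of $\Fix g$. There is $h\in G$ such that $\Fix(gh)$ is the union of $D$ and a null set, and $h\in N_y$ for every finite subset $y$ of the interior of $D$.
\end{lemma}
\begin{proof}
Let $\rho\geq0$ be a smooth function with zero set $D$. Embed $M$ in a Euclidean space, and consider the functions $H=\rho F$ where $F$ is affine. Their differentials vanish on $D$ and span the cotangent space at every other point. Those with zero mean form a subspace of codimension one. Since $\dim M\geq2$, the linear map $H\mapsto dH(p)$ is nonzero on this subspace for every $p\notin D$. By Fubini's theorem, some $H$ with zero mean has $dH\neq0$ almost everywhere outside $D$.

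Let $\phi^t$ be its flow. If $dH(p)\neq0$, then $\phi^tp=g^{-1}p$ for at most countably many $t$. Applying Fubini's theorem again, we find $t$ such that $\Fix(g\phi^t)\setminus D$ is null. Put $h=\phi^t$. If $y$ lies in the interior of $D$, then $H$ vanishes near $y$ and has zero mean, so $h\in N_y$.
\end{proof}

\begin{remark}\label{rmk:fat}
Take $g=1$, and let $D$ be nowhere dense and of positive measure. Then $\mu(\Fix h)>0$ and $\Fix^\circ h$ is empty. This proves the assertion of Remark \ref{rmk:limits}.
\end{remark}

\section{Classification of characters}

\subsection{Arbitrary characters}\label{ss:main}

\begin{thm}\label{thm:main}
Let $\chi$ be a character of $\Ham(M)$. There are nonnegative numbers $w_0,w_1,\ldots$ and $w_\infty$ with sum $1$, and an invariant character $\psi_k$ of $\Pi_k$ for each finite $k$ with $w_k>0$, such that for all $g$
\begin{equation}\label{eq:main}
\Big|\chi(g)-w_\infty\delta(g)-\sum_{k\geq0}w_k\chi_{\psi_k}(g)\Big|
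\leq\sum_{k\geq1}w_k\big(\mu(\Fix g)^k-\mu(\Fix^\circ g)^k\big).
\end{equation}
In particular, \eqref{eq:intro} holds on all tame elements. All data $(w_k,\psi_k)$ occur. Two characters have the same data if and only if they agree on tame elements.
\end{thm}
\begin{proof}
Let $E$ and $w_k$ be as in \ref{ss:random}. Fix a finite $k$ with $w_k>0$. Since $|\tau(\pi(g)E(A))|\leq\tau(E(A))$, there is a measurable function $\varphi_g$ on $X_k$ with $|\varphi_g|\leq1$ and
\begin{equation}\label{eq:phi}
\tau(\pi(g)E(A))=w_k\int_A\varphi_g\,d\mu_k\qquad(A\subset X_k).
\end{equation}

We first show that $\varphi_g=0$ almost everywhere outside $\{x\subset\Fix g\}$. If $gA\cap A=\emptyset$, then
$$\tau(\pi(g)E(A))=\tau(E(A)\pi(g)E(A))=\tau(E(A)E(gA)\pi(g))=0.$$
Countably many such sets cover $\{x:gx\neq x\}$, so $\varphi_g$ vanishes almost everywhere on this set. If $gx=x$ but $x\not\subset\Fix g$, then $x$ contains two distinct points $p$ and $gp$. These configurations form a null set.

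Now let $g\in K_x$. Cut-off translations supported near $x$ commute with $g$, so they preserve the complex measure \eqref{eq:phi}. Hence $\varphi_g$ is almost everywhere constant near $x$. Denote the constant by $\psi_x(g)$. For all sufficiently small neighborhoods $A$ of $x$,
$$\psi_x(g)=\frac{\tau(\pi(g)E(A))}{\tau(E(A))}.$$
One neighborhood serves for any finite set of elements of $K_x$. Therefore $\psi_x$ is positive definite and $\psi_x(1)=1$. The equivariance of $E$ gives $\psi_{fx}(fgf^{-1})=\psi_x(g)$. An element $h\in N_x$ belongs to $G(U)$ for some $U$ with $\overline U\cap x=\emptyset$. For small $A$ one has $E(A)\leq P(U)$, so $\pi(h)E(A)=E(A)$ and $\psi_x(gh)=\psi_x(g)$. Thus the $\psi_x$ form an invariant character $\psi_k$ of $\Pi_k$.

It follows that $\tau(\pi(g)z_k)-w_k\chi_{\psi_k}(g)$ is $w_k$ times the integral of $\varphi_g$ over the configurations that lie in $\Fix g$ but not in $\Fix^\circ g$. Their measure is $\mu(\Fix g)^k-\mu(\Fix^\circ g)^k$. Summing over $k$ and using Lemma \ref{lemma:regular}, we get \eqref{eq:main}. By Lemma \ref{lemma:induced}, any data define a character by formula \eqref{eq:intro}.

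It remains to recover the data from the values of \eqref{eq:intro} on tame elements. Let $x=\{x_1,\ldots,x_k\}$ and $g\in K_x$. Choose small disjoint closed balls $D_i\subset\Fix^\circ g$ centered at the $x_i$, each of measure $v$. For $S\subset\{1,\ldots,k\}$, apply Lemma \ref{lemma:perturb} to $g$ and $D_S=\bigcup_{i\in S}D_i$. We get a tame element $g_S=gh_S\neq1$ with
$$\chi(g_S)=\sum_{m\geq0}w_m\int_{y\subset D_S}(\psi_m)_y(g)\,d\mu_m(y).$$
In the alternating sum over $S$, only the configurations $y$ that meet every $D_i$ remain. There are none with fewer than $k$ points, and those with more than $k$ points contribute at most $(kv)^{k+1}$. Hence
$$
w_k\,(\psi_k)_x(g)=\lim_{v\to0}\frac1{k!\,v^k}\sum_S(-1)^{k-|S|}\chi(g_S).
$$
For $g=1$ this determines $w_k$. If $w_k>0$, it then determines $\psi_k$.
\end{proof}

\begin{cor}\label{cor:extreme}
If $\chi$ is an extreme character other than $1$ and $\delta$, then there is $k\geq1$ such that $|\chi(g)|\leq\mu(\Fix g)^k$ for all $g$.
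\end{cor}
\begin{proof}
The algebra $\cM$ is a factor, so one of the central projections $z_k$, $z_\infty$ equals $1$. Apply \eqref{eq:main}.
\end{proof}

\begin{cor}\label{cor:separable}
Every homomorphism from $\Ham(M)$ to the unitary group of a finite von Neumann algebra with separable predual is trivial.
\end{cor}
\begin{proof}
Compose the homomorphism with a faithful normal tracial state to get a character $\chi$. Let $\phi^t$ be the flow of a Morse function. The distribution of minimal periods has at most countably many atoms. So $\mu(\Fix\phi^t)=0$, and hence $\chi(\phi^t)=w_0$, for all $t$ outside a countable subgroup of $\R$. Representatives of its cosets give uncountably many unitaries at mutual $L^2$-distance $\sqrt{2-2w_0}$. By separability, $w_0=1$. Then $\chi=1$ by \eqref{eq:main}, and the homomorphism is trivial.
\end{proof}

\subsection{Continuous characters}\label{ss:Hamming}
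The Hamming metric is a bi-invariant metric on the group of all measure preserving Borel automorphisms of $M$, taken modulo null sets. The next lemma is in the spirit of the approximation lemma of Katok \cite{Ka}. Its proof uses the simplicity of the full group $[\Gamma]$ of a countable group $\Gamma$ that acts ergodically on a nonatomic standard probability space and preserves the measure (\cite{E}; \cite{Ke}, Section 4). Here $[\Gamma]$ consists of the Borel automorphisms that preserve almost every $\Gamma$-orbit.

\begin{lemma}\label{lemma:dense}
Let $U$ be connected and open, and let $g\in G$ be the identity outside $U$. Then $g$ lies in the closure $\overline{G(U)}$ for the Hamming metric.
\end{lemma}
\begin{proof}
For a Darboux ball $B\subset U$, let $s_B$ be the reflection in the center on $B$ and the identity elsewhere. A radial Hamiltonian with support in $B$ produces this reflection on a slightly smaller ball, and its integral can be corrected in the remaining shell. So $s_B\in\overline{G(U)}$.

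Let $\gamma,\gamma'$ be germs of symplectomorphisms of $U$ at a point $p$, such that $p,\gamma p,\gamma'p$ are distinct. For a Borel set $A$ near $p$, let $c(A)$ be the cycle
$$y\mapsto\gamma y\mapsto\gamma'y\mapsto y\qquad(y\in A),$$
extended by the identity. We claim that $c(A)\in\overline{G(U)}$ for all $A$ in some neighborhood of $p$. After conjugation by an element of $G(U)$, we may assume that $p=0$, $\gamma y=v-y$ and $\gamma'y=-v-y$, in a Darboux ball of radius $3|v|$ contained in $U$.

Let $B_\pm$ be the balls of radius $\frac35\varepsilon|v|$ with centers $q\pm\frac12\varepsilon v$, where $q$ and $\varepsilon$ are small. Put $s_\pm=s_{B_\pm}$ and $L=B_+\cap B_-$. The sets $s_-L$, $L$, $s_+L$ lie in three disjoint closed slabs orthogonal to $v$, and $s_\pm L$ does not meet $B_\mp$. Hence $(s_+s_-)^2$ permutes these three sets cyclically and is the identity elsewhere. Conjugate it by cut-off translations that move $s_\pm L$ by $\pm(1-\varepsilon)v-2q$ and fix $L$. The result is $c(L)^{\pm1}$. The sets $L$ are all the small homothetic copies of one convex body near $0$. By the Vitali covering theorem, their finite disjoint unions approximate $A$ in measure. This proves the claim.

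Let $\Gamma$ be generated by $g$ and countably many cut-off translations in $U$, chosen so that $\Gamma$ is ergodic on $U$. An element of order three in $[\Gamma]$ is a countable product of disjoint cycles $c(A)$ as in the claim, so it lies in $\overline{G(U)}$. Such elements generate a nontrivial normal subgroup of $[\Gamma]$, hence all of $[\Gamma]$. In particular $g\in\overline{G(U)}$.
\end{proof}

\begin{thm}\label{thm:Hamming}
The characters of $\Ham(M)$ that are continuous in the Hamming metric are exactly the functions
$$\chi(g)=\sum_{k\geq0}w_k\,\mu(\Fix g)^k,\qquad w_k\geq0,\quad\sum w_k=1.$$
\end{thm}
\begin{proof}
The function $\mu(\Fix g)^k$ is an invariant average of characteristic functions of subgroups, so it is a character. It is Lipschitz in the Hamming metric, and the series converges uniformly.

Conversely, let $\chi$ be continuous. Then $\pi$ is continuous from the Hamming metric to the $L^2$ norm of $\tau$. Fix $g\in G$ and $\eta>0$. There is a connected dense open set of measure less than $\eta$; take thin neighborhoods of paths from a base point to the points of a countable dense set. Let $U$ be its union with $M\setminus\Fix g$. Then $U$ is connected, and Lemma \ref{lemma:dense} gives $\pi(g)P(U)=P(U)$. So $\varphi_g=1$ almost everywhere on $\{x\cap U=\emptyset\}$, in the notation of \eqref{eq:phi}. Letting $\eta\to0$, we see that $\varphi_g$ is the characteristic function of $\{x\subset\Fix g\}$. Thus
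$$\chi(g)=w_\infty\delta(g)+\sum_{k\geq0} w_k\,\mu(\Fix g)^k.$$
Since $\delta$ is not continuous, $w_\infty=0$.
\end{proof}

\section{The case of the two-sphere}

Let $M=S^2$, and let $x$ be a point. Every compactly supported area preserving diffeomorphism of the open disc $S^2\setminus x$ is Hamiltonian, and its Calabi invariant $\Cal_x$ is a real number \cite{MS}. Therefore $K_x=\Ham_c(S^2\setminus x)$, and $\Cal_x$ identifies $\Pi_1$ with $\R$. This identification is $G$-equivariant. The invariant characters of $\Pi_1$ are thus all the characters of the discrete group $\R$. In particular, for any real $\lambda$,
$$
\chi_\lambda(g)=\int_{\Fix^\circ g}e^{i\lambda\Cal_x(g)}\,d\mu(x)
$$
is a character of $\Ham(S^2)$.

Let $H$ be a smooth function of the height, with zero mean. Assume that $H$ equals a constant $c\neq0$ on a closed polar cap $D$, and that its only other critical point is the opposite pole. For small $t>0$, the flow $\phi^t$ of $H$ fixes only $D$ and that pole. If $x$ is interior to $D$, then $H-c$ has compact support in $S^2\setminus x$, so $\Cal_x(\phi^t)=-tc$. We get
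$$\chi_\lambda(\phi^t)=\mu(D)\,e^{-i\lambda tc}.$$
For $\lambda\neq0$ the character $\chi_\lambda$ is not real. Hence it is not the measure of the fixed set for any measure preserving action of $\Ham(S^2)$.

\end{document}
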